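\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Toral rank conjecture, \cite{Halp}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pd}{\partial}
\newcommand{\es}{\varnothing}
\DeclareMathOperator{\hrk}{hrk}
\DeclareMathOperator{\Sq}{Sq}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}
\title{Doubling operation for torus actions and the toral rank conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This note introduces a doubling operation for spaces with a torus action and uses it to prove the toral rank conjecture for spaces whose homology has no $2$-torsion. With no assumption on torsion, we show that an almost free action of $T^r$ forces the sum of the mod~$2$ Betti numbers to be at least $2^r$. We also obtain an inequality for Poincar\'e series, which plays the role of Ustinovsky's formula \cite{U1} for the $h$-polynomial of a doubled polytope, and we describe the free actions that attain the bound. The rational conjecture for spaces with $2$-torsion is not settled here. Our method is a geometric form of an algebraic argument of VandeBogert \cite{V}, combined with Smith theory.

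Throughout, $T=T^r$ is a torus, spaces are nonempty, and compact spaces are Hausdorff. An action is \emph{almost free} if all its stabilizers $T_x$ are finite, and we call it \emph{odd} if they are all of odd order. Cohomology has coefficients in $\F$ unless others are shown. For compact spaces we use \v Cech cohomology, which agrees with singular cohomology for finite complexes and compact manifolds. Put
$$b(X)=\sum_i\dim H^i(X;\F),\qquad \hrk(X)=\sum_i\dim H^i(X;\Q).$$

\begin{definition}
\emph{The double} of a $T$-space $X$ is the orbit space $L(X)=(X\times X)/T$ of the diagonal action, together with the involution $\tau[x,y]=[y,x]$.
\end{definition}

Let $T[2]\cong\F^r$ be the group of elements $g\in T$ with $g^2=1$.

\begin{lemma}\label{fix}
For an odd action on a compact space $X$, the map $(g,[x])\mapsto[x,gx]$ is a homeomorphism of $T[2]\times X/T$ onto the fixed set $L(X)^\tau$.
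\end{lemma}

\begin{proof}
The map is well defined and takes values in $L(X)^\tau$. If $[x,y]$ is fixed, then $y=sx$ and $x=sy$ for some $s\in T$, so $s^2\in T_x$. Since $T_x$ has odd order, $s^2=w^2$ for some $w\in T_x$. Then $g=sw^{-1}$ lies in $T[2]$ and $y=gx$. If $[x,gx]=[x',g'x']$, then $[x]=[x']$ and $g^{-1}g'\in T_x\cap T[2]=\{1\}$. Thus we have a continuous bijection between compact spaces.
\end{proof}

\begin{lemma}\label{upper}
For an odd action on a compact space $X$ with $b(X)<\infty$, we have $b(X/T)<\infty$ and $b(L(X))\le b(X)\,b(X/T)$.
\end{lemma}

\begin{proof}
Let $W$ be a compact $T$-space with $b(W)<\infty$, and let $\pi\colon(X\times W)/T\to X/T$ be the projection. The fibre over $[x]$ is $W/T_x$, the image of the map $j_x\colon w\mapsto[x,w]$. The group $T_x$ has odd order, and it acts trivially on $H^*(W)$ because $T$ is connected. Hence $j_x^*$ identifies the cohomology of the fibre with $H^*(W)$ \cite[III.7.2]{Br}. This identification depends only on the orbit of $x$, again because $T$ is connected.

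By the tube theorem \cite[II.5.4]{Br}, the point $x$ has an invariant neighbourhood $U$ with an equivariant map $U\to T/T_x$. It induces a map $(U\times W)/T\to W/T_x$. Therefore every class in $H^*(W)$ extends to a class on $\pi^{-1}(U/T)$ whose pullback by $j_y$ is the given class for all $y\in U$. So the Leray sheaves of $\pi$ are constant, and the Leray spectral sequence has the form
$$E_2=H^*(X/T)\otimes H^*(W)\ \Longrightarrow\ H^*\bigl((X\times W)/T\bigr).$$
Taking $W=X$ gives the required inequality.

To prove finiteness, suppose first that $r=1$ and take $W=T$. We obtain a Gysin sequence for $X\to X/T$ with Euler class $e\in H^2(X/T)$. It shows that each $H^i(X/T)$ is finite-dimensional and that multiplication by $e$ is bijective in large degrees. But $e$ is induced from the nerve of a finite cover, so it is nilpotent. Hence $H^i(X/T)=0$ for large $i$. The general case follows by induction, since the action of $T/S^1$ on $X/S^1$ is again odd.
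\end{proof}

These two lemmas have a graded counterpart, valid for arbitrary stabilizers. Write $P(X;q)$ and $P_T(X;q)$ for the Poincar\'e series of $H^*(X)$ and of the equivariant cohomology $H^*_T(X)$.

\begin{theorem}\label{series}
Let $X$ be a $T$-CW complex with $b(X)<\infty$. Then, coefficient by coefficient,
$$\frac{(1+q^2)^r\,P_T(X;q^2)}{1-q}\ \le\ \frac{P_T(X\times X;q)}{1-q}\ \le\ \frac{P(X;q)\,P_T(X;q)}{1-q}.$$
In particular, if $\ell=\dim H^*_T(X)$ is finite, then
\begin{equation}\label{chain}
2^r\ell\ \le\ \dim H^*_T(X\times X)\ \le\ b(X)\,\ell .
\end{equation}
\end{theorem}

\begin{proof}
Put $X'=X\times ET$, $Y=X'/T$ and $Z=L(X')$, so that $H^*(Y)=H_T^*(X)$ and $H^*(Z)=H^*_T(X\times X)$. The projection $Z\to Y$ is a bundle with fibre $X'$ and connected structure group. Its spectral sequence gives the second inequality.

Let $C=\{1,\tau\}$ and $H^*(BC)=\F[u]$. The Poincar\'e series of $H_C^*(Z)$ is at most $P_T(X\times X;q)/(1-q)$. So it suffices to find a large free $\F[u]$-submodule of $H_C^*(Z)$.

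For $g=(g_1,\dots,g_r)\in T[2]$ the map $s_g\colon Y\to Z$, $[x]\mapsto[x,gx]$, lands in the fixed set. It induces a homomorphism $s_g^*\colon H_C^*(Z)\to H^*(Y)[u]$. The principal $T$-bundle $X'\times X'\to Z$ is $C$-equivariant; let $v_1,\dots,v_r\in H^2_C(Z)$ be its equivariant Chern classes mod~$2$. Its pullback by $s_g$ is the bundle $X'\to Y$ with $\tau$ acting as $g$. Therefore
$$s_g^*v_i=t_i+g_iu^2,$$
where $t_i$ are the Chern classes of $X'\to Y$. For $a\in H^j(Y)$, let $Q(a)\in H_C^{2j}(Z)$ be the pullback of Steenrod's external square of $a$ along $Z\to Y\times Y$. The composite of $s_g$ with this map is the diagonal, so $s_g^*Q(a)=\sum_iu^{j-i}\Sq^ia$ for every $g$ \cite[Ch.~VII]{SE}.

Let $a$ run over a homogeneous basis of $H^*(Y)$. The elements $s_g^*Q(a)$ are independent over $\F[u]$, as their components of lowest degree in $H^*(Y)$ show. We claim that the classes $Q(a)\prod_{i\in J}v_i$, where $J\subset\{1,\dots,r\}$, are independent too. A nontrivial relation would give elements $c_J\in H^*(Y)[u]$, not all zero, such that
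$$\sum_Jc_J\prod_{i\in J}(t_i+g_iu^2)=0\quad\text{for all } g\in T[2].$$
Choose $J$ maximal with $c_J\ne0$ and sum over all $g$ supported in $J$. This gives $u^{2|J|}c_J=0$, a contradiction. So these classes span a free submodule with Poincar\'e series $(1+q^2)^rP_T(X;q^2)/(1-q)$. Finally, \eqref{chain} compares the coefficients of a high power of $q$.
\end{proof}

Suppose, for example, that $T^{m-n}\subset T^m$ acts freely on the moment-angle manifold $Z_P$ of a simple $n$-polytope with $m$ facets. Then $P_T(Z_P;q)=h(P)(1,q^2)$, see \cite{BP}, and by \cite{U1} the numerator on the left in Theorem~\ref{series} is $h(L(P))(1,q^2)$, where $L(P)$ is the doubled polytope.

We now turn to the application.

\begin{conjecture}
An almost free action of $T^r$ on a finite-dimensional space $X$ can exist only if $\hrk(X)\ge2^r$.
\end{conjecture}

The conjecture is known for $r\le3$, and linear lower bounds hold in general \cite{AP,A}. It holds for subtori of $T^m$ acting on moment-angle manifolds and complexes \cite{U1,CL}. It also holds when the orbit space is formal, by Walker's theorem on Betti numbers of modules \cite{W,U2,AZ}.

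Recently VandeBogert \cite{V} proved Carlsson's conjecture for $(\Z/2)^r$, by comparing the tensor square of a differential module with its Tate construction. That paper also announces a topological proof for finite simplicial sets, joint with Walker. For a torus acting on a finite complex, his result gives $b(X)\ge2^{r-s}$, where $s$ is the largest $2$-rank of a stabilizer. This covers odd actions on finite complexes, and Lemmas~\ref{fix} and~\ref{upper} are the geometric form of his count. For a general almost free action, however, $s$ may be equal to $r$. We show that the term $s$ can be removed.

\begin{theorem}\label{main}
Let $T^r$ act almost freely on $X$, where either
\begin{itemize}
\item[(a)] $X$ is compact and the action is continuous, or
\item[(b)] $X$ is a finite-dimensional $T$-CW complex with finitely generated integral homology.
\end{itemize}
Then $b(X)\ge2^r$.
\end{theorem}

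In case (b) there may be infinitely many orbit types. We shall use the Smith inequality. For a group of order two it is \cite[III.7.9]{Br}, and the general case follows by induction on the order.

\begin{lemma}\label{smith}
Let a finite $2$-group $G$ act on a space $X$ that is compact, or paracompact and finite-dimensional. Then $b(X^G)\le b(X)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $b(X)<\infty$. First we show that the $2$-subgroups of the stabilizers have bounded order.

In case (a), let $X_k$ be the set of points fixed by some subgroup of order $2^k$. There are finitely many such subgroups of $T$, so $X_k$ is closed. The sets $X_k$ decrease and have empty intersection. By compactness, $X_k=\es$ for large $k$.

In case (b), the groups $H_T^i(X;\Z)$ are finitely generated, and $H_T^i(X;\Q)=H^i(X/T;\Q)$ vanishes for large $i$. Hence there are positive integers $M$ and $N$ such that $Nt_i^M=0$ in $H_T^*(X;\Z)$, where $t_1,\dots,t_r$ are the Chern classes of the coordinate characters. Suppose that a cyclic group $\Gamma\subset T$ of order $2^k$ fixes a point. Some coordinate character is faithful on $\Gamma$, and the corresponding class $t_i^M$ restricts to a generator of $H^{2M}(B\Gamma;\Z)=\Z/2^k$. So $2^k$ divides $N$, and all $2$-subgroups of stabilizers have order at most $N^r$.

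Now choose a $2$-subgroup $G\subset T$ of maximal order with $X^G\ne\es$, and put $V=X^G$. The quotient $T'=T/G$ is again a torus of rank $r$, and it acts on $V$ with stabilizers $T_x/G$. By maximality, $G$ is the Sylow $2$-subgroup of $T_x$ for every $x\in V$. So the action of $T'$ on $V$ is odd. Lemma~\ref{smith} gives $b(V)\le b(X)$, and it remains to show that $b(V)\ge2^r$.

In case (a), form the double $L(V)$ with respect to $T'$. By Lemmas~\ref{fix}, \ref{smith} and~\ref{upper},
$$2^r\,b(V/T')=b\bigl(L(V)^\tau\bigr)\le b(L(V))\le b(V)\,b(V/T'),$$
and $0<b(V/T')<\infty$.

In case (b), $V$ is a finite-dimensional $T'$-CW complex. Each group $H_{T'}^i(V)$ is finite-dimensional because $b(V)<\infty$. It equals $H^i(V/T')$ because the action is odd, so it vanishes for large $i$. Thus \eqref{chain} applies to $V$.
\end{proof}

\begin{corollary}\label{cor}
Let $X$ be as in Theorem \ref{main}, and in case (a) suppose that $X$ is homotopy equivalent to a finite complex. Let $\nu$ be the number of cyclic summands in the $2$-primary torsion of $H_*(X;\Z)$. Then $\hrk(X)\ge2^r-2\nu$. In particular:
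\begin{itemize}
\item[(i)] if $H_*(X;\Z)$ has no $2$-torsion, the toral rank conjecture holds for $X$, with coefficients in any field;
\item[(ii)] whatever the torsion, every CW complex homotopy equivalent to $X$ has at least $2^r$ cells, and if $X$ is a closed smooth manifold, every Morse function on $X$ has at least $2^r$ critical points.
\end{itemize}
\end{corollary}

\begin{proof}
By the universal coefficient theorem, $b(X)=\hrk(X)+2\nu$, and the sum of the Betti numbers over any field is at least $\hrk(X)$. The number of cells, or of critical points, is at least $b(X)$.
\end{proof}

Next we describe the case of equality for odd actions, which include all free ones. The analogous statement for modules is due to Walker \cite{W}, and the first step below is modelled on his argument. No formality assumption is needed. Put $S=H^*(BT)=\F[t_1,\dots,t_r]$ and $\m=(t_1,\dots,t_r)$.

\begin{theorem}\label{equal}
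Let $X$ be a finite $T$-CW complex with an odd action. Then $b(X)=2^r$ if and only if $H^*_T(X)\cong S/(f_1,\dots,f_r)$ as an $S$-algebra, where $f_1,\dots,f_r$ is a homogeneous regular sequence. In this case $H_*(X;\Z)$ has no $2$-torsion, and $H^*(X;\Q)$ is an exterior algebra on $r$ generators of odd degree.
\end{theorem}

\begin{proof}
If $H_T^*(X)$ has this form, the Eilenberg--Moore spectral sequence gives $b(X)\le2^r$, and equality follows from Theorem~\ref{main}. Conversely, let $b(X)=2^r$. Then $X$ is connected, since Theorem~\ref{main} applies to each component. Put $H=H^*(X)$ and $\ell=\dim H_T^*(X)$.

We use the singular Cartan model of Franz \cite{Fr}. This is a differential graded $S$-algebra $S\otimes C^*(X)$, natural in $X$, which reduces modulo $\m$ to the cochain algebra of $X$ and has cohomology $H_T^*(X)$. By the perturbation lemma it is homotopy equivalent over $S$ to a complex $F=(S\otimes H,d)$ with $dF\subset\m F$. The product transfers to an $S$-linear chain map $\mu\colon F\otimes_SF\to F$ that reduces modulo $\m$ to the cup product. The cross product maps $F\otimes_SF$ to the model of $X\times X$. It is a quasi-isomorphism, since it is one modulo $\m$. So \eqref{chain} gives
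\begin{equation}\label{eq}
\dim H^*(F\otimes_SF)=\ell\dim H.
\end{equation}

Choose a homogeneous basis $e_0=1,e_1,e_2,\dots$ of $H$ in order of degree. Let $F_k$ be the submodule of $F$ spanned by $e_0,\dots,e_k$, so that $dF_k\subset F_{k-1}$. Let $\varepsilon\colon F\to S$ take the coefficient of $e_0$, and put $I=\varepsilon(dF)$. This ideal has finite codimension in $S$, because high powers of the $t_i$ are boundaries in $F$.

\emph{Step 1: $dF\subset IF$.} The filtration $F_k\otimes_SF$ has $\dim H$ quotients $e_k\otimes F$, each with cohomology of dimension $\ell$. By \eqref{eq}, all its connecting homomorphisms vanish. Hence there are cycles $z_k\in e_k\otimes1+F_{k-1}\otimes_SF$. The map $\varepsilon$ induces a chain map $F\to S/I$, where $S/I$ has zero differential. So the elements $(1\otimes\varepsilon)z_k$ are cycles in $F/IF$. They form a basis over $S/I$, being unitriangular with respect to the $e_k$. Thus the differential of $F/IF$ is zero.

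\emph{Step 2: $I$ has $r$ generators.} The elements $\varepsilon(de_k)$ generate $I$. Choose $x_1,\dots,x_N$ among the $e_k$, in order of degree, so that the elements $f_j=\varepsilon(dx_j)$ form a basis of $I/\m I$. Then $N\ge r$. By Step~1 there are unique linear maps $\pd_j\colon H\to H$, of degree $-\deg x_j$, such that
$$da\equiv\sum_jf_j\,\pd_ja\pmod{\m IF},\qquad a\in H.$$
Reducing the identity $d\mu(a\otimes a')=\mu(da\otimes a')+\mu(a\otimes da')$ modulo $\m IF$ shows that each $\pd_j$ is a derivation of $H$. By construction $\varepsilon(\pd_jx_i)=\delta_{ij}$. Comparing degrees, we get $\pd_jx_j=1$ and $\pd_jx_i=0$ for $i<j$.

It follows by induction on $j$ that the square-free monomials in $x_1,\dots,x_j$ are linearly independent. Indeed, if $a+a'x_j=0$, where $a$ and $a'$ involve only $x_1,\dots,x_{j-1}$, then applying $\pd_j$ gives $a'=0$. Therefore $2^N\le\dim H=2^r$. So $N=r$, and $f_1,\dots,f_r$ is a regular sequence.

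\emph{Step 3: $H^*(F)=S/I$.} The associated graded ring of the $I$-adic filtration of $S$ is $(S/I)[y_1,\dots,y_r]$. Since $d$ raises this filtration, the spectral sequence of $F$ has first page $(S/I)[y]\otimes H$. Filter this page by the powers of $\m/I$. The quotients consist altogether of $\dim S/I$ copies of the complex $\F[y]\otimes H$ with differential $\sum_j y_j\pd_j$.

This differential squares to zero, so $H$ is a module over the exterior algebra on $\pd_1,\dots,\pd_r$. The module is free of rank one, because it has dimension $2^r$ and $\pd_1\cdots\pd_r(x_1\cdots x_r)=1$. Thus $\F[y]\otimes H$ is the Koszul complex of $y_1,\dots,y_r$, and its cohomology is one-dimensional. We obtain $\ell\le\dim S/I$. On the other hand, the composite $S\to H^*(F)\to S/I$ is surjective. Hence $H_T^*(X)=S/I$.

Finally, $H_T^*(X)$ is concentrated in even degrees, so $H_T^*(X;\Z_{(2)})$ is free over $\Z_{(2)}$. By Nakayama's lemma it is the quotient of $\Z_{(2)}[t_1,\dots,t_r]$ by lifts $\tilde f_1,\dots,\tilde f_r$ of the $f_j$. This quotient has finite rank, so the lifts form a regular sequence over $\Q$. Consequently the Borel fibration has Sullivan model $\Q[t_1,\dots,t_r]\otimes\Lambda(\xi_1,\dots,\xi_r)$ with $d\xi_j=\tilde f_j$, and its fibre $X$ has model $(\Lambda(\xi_1,\dots,\xi_r),0)$. In particular $\hrk(X)=b(X)$, so there is no $2$-torsion.
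\end{proof}

Let us return to moment-angle manifolds. The inequality $\hrk(Z_P)\ge2^{m-n}$ of \cite{U1} confirms the conjecture for subtori of the standard torus $T^m$, whereas Corollary~\ref{cor} applies to all continuous actions. The integral cohomology of $Z_P$ is the sum of the reduced cohomology groups of the full subcomplexes of the sphere dual to $\pd P$ \cite[\S4.5]{BP}. So the conjecture holds for every almost free action on $Z_P$ whenever these subcomplexes have no $2$-torsion. By Alexander duality this is the case for all simple polytopes of dimension at most four, and by the K\"unneth formula also for their products.

We close with a remark on the remaining case. Iyengar and Walker \cite{IW} constructed, in every characteristic other than two, free complexes over a polynomial ring in $r\ge8$ variables that have nonzero finite-dimensional homology and rank less than $2^r$. So the assumption on $2$-torsion in Corollary~\ref{cor}(i) cannot be removed by an argument that applies to all such complexes.

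\end{document}
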